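\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]

\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\R{\mathbb{R}}
\def\T{\mathbb{T}}
\def\bA{{\bf A}}
\def\cF{\mathcal{F}}
\def\cL{\mathcal{L}}
\def\ex{\mathrm{ex}}
\def\Frob{\mathrm{Frob}}

\begin{document}

\title{Frobenius elements, Diophantine equations and limits of functions on abelian groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The largest density of a subset of $\Z_p$ avoiding a finite family of linear configurations of finite complexity is known to converge as the prime $p$ grows. We determine what happens in $\Z_p^d$. The density is asymptotically a continuous function of the Frobenius element of $p$ in the absolute Galois group of $\Q$. For $d\geq 2$ this function need not be constant: linear configurations in the plane can detect whether any given polynomial has a zero modulo $p$. As a result, for $d\geq 2$ the possible spaces of limits of functions on $\Z_p^d$ are classified by the conjugacy classes of closed procyclic subgroups of the Galois group. In the compact case the same mechanism detects rational and integral points. In particular, no algorithm approximates the largest measure of a subset of the unit square avoiding given affine configurations. The proofs are carried out on ultra product groups.
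\end{abstract}

\tableofcontents

\section{Introduction}

The limit theory of functions on abelian groups grew out of higher order Fourier analysis. Szegedy \cite{Sz} showed that if the densities of linear configurations converge along a sequence of functions, then the limiting densities are represented by a function on a compact nilspace. For a given family of groups this leads to three questions.

\medskip
\noindent 1.) {\it Which limits occur?}

\noindent 2.) {\it Do extremal densities converge as the group grows?}

\noindent 3.) {\it Can extremal densities be computed?}
\medskip

\noindent We study the first two for the groups $\Z_p^d$, where $\Z_p=\Z/p\Z$ with $p$ prime, and the third in the compact case. We write $\T=\R/\Z$.

\begin{definition}[Configurations] A $d$-dimensional {\bf configuration} is a list $F=(L_1,\dots,L_k)$ of integer $d\times l$ matrices such that each $L_j$ has rank $d$ and any two of them, stacked, have rank $2d$. If $A$ is an abelian group, a {\bf solution} of $F$ in $B\subseteq A^d$ is an element $x\in A^l$ with $L_jx\in B$ for every $j$.
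\end{definition}

The rank condition is called finite complexity. For $d=1$ it says that the forms are pairwise non-proportional. Examples in the plane are the equation $x+My=z$ with $\det M\neq 0$, and the similar copies of a fixed finite subset of $\Z[i]$. See \cite{BSST} for other work on such matrix patterns. For compact $A$ and measurable $f:A^d\to[0,1]$ put
$$t(F,f)=\int_{A^l}\prod_{j=1}^k f(L_jx)\,dx .$$
For a family $\cF$ of configurations, $\ex(\cF,A^d)$ is the supremum of the Haar measures of the Borel sets that contain no solution of any member of $\cF$. Degenerate solutions count as solutions.

In dimension one the second question has a positive answer. Croot \cite{Cr} proved this for the minimal density of three-term progressions. Candela and Sisask \cite{CS1} proved that $\ex(\cF,\Z_p)$ converges for finite families of equations in at least three variables, answering an analogue of a question of Ruzsa. In \cite{CS2} they extended both results to all one-dimensional configurations. Limit objects for low complexity were described in \cite{Sz2},\cite{CSz}.

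A configuration has fixed integer coefficients and never multiplies two variables. One might therefore expect that in any dimension it cannot tell large primes apart. This is false, and the dependence on the prime can be identified exactly. Let $\mathfrak G=\mathrm{Gal}(\overline\Q/\Q)$, and for each prime $p$ choose a Frobenius element $\Frob_p\in\mathfrak G$.

\begin{theorem}[Frobenius law]\label{frob} For every finite family $\cF$ of $d$-dimensional configurations there is a continuous class function $\phi_\cF:\mathfrak G\to[0,1]$ such that
$$\ex(\cF,\Z_p^d)=\phi_\cF(\Frob_p)+o(1)\qquad(p\to\infty).$$
It satisfies $\phi_\cF(\sigma^j)\geq\phi_\cF(\sigma)$ for all $\sigma\in\mathfrak G$ and $j\in\Z$.
\end{theorem}

Thus, up to any prescribed error, the extremal density depends only on how $p$ splits in one number field, and the completely split primes are the best ones. By Chebotarev's theorem the extremal density has a limiting distribution over the primes. For $d=1$ the function $\phi_\cF$ is constant by \cite{CS2}. The next theorem shows that in the plane every number field is needed.

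\begin{theorem}[Universality]\label{univ} Let $P\in\Z[t_1,\dots,t_s]$. There is $\alpha>0$, depending only on $s$ and the degree of $P$, with the following property. For every $\epsilon>0$ there is a finite family $\cF$ of two-dimensional configurations such that for all large primes $p$
\begin{enumerate}
\item $\ex(\cF,\Z_p^2)\geq\alpha$ if $P$ has a zero modulo $p$,
\item $\ex(\cF,\Z_p^2)\leq\epsilon$ if $P$ has no zero modulo $p$.
\end{enumerate}
\end{theorem}

For example, there is a family for which the extremal density at all large primes $p\equiv 1\pmod 4$ is a thousand times greater than at all large primes $p\equiv 3\pmod 4$.

We turn to the first question. The density vector of $f$ is the list of all the numbers $t(F,f)$. It is a point of a countable power of $[0,1]$, on which we fix a metric. Let $\cL_d(p)$ be the compact set of density vectors of functions $f:\Z_p^d\to[0,1]$. Compact sets are compared in the Hausdorff metric.

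\begin{theorem}[Classification of limit spaces]\label{spaces} There is a continuous map $\sigma\mapsto\cL_d(\sigma)$ on $\mathfrak G$ such that the distance between $\cL_d(p)$ and $\cL_d(\Frob_p)$ tends to $0$ as $p\to\infty$. If $d\geq 2$, then $\cL_d(\sigma)\subseteq\cL_d(\tau)$ if and only if $\tau$ is conjugate to an element of the closed subgroup generated by $\sigma$.
\end{theorem}

Consequently, for $d\geq 2$ and $p_n\to\infty$, the sets $\cL_d(p_n)$ converge if and only if every polynomial in $\Z[t]$ either has a root modulo $p_n$ for all large $n$ or has none for all large $n$.

\begin{remark} Theorems \ref{frob} and \ref{spaces} do not cover patterns of infinite complexity, such as corners. Theorem \ref{univ} uses a finite family, and we do not know whether a single configuration suffices. The proofs give no rates of convergence.
\end{remark}

We close this overview with the method. Let $\bA$ be an ultra product of groups $\Z_{p_n}$ with $p_n\to\infty$. It is both a probability space and a field of characteristic zero. We show that the structured part of a function on $\bA^d$ is described by commuting $d$-tuples in lattices of nilpotent Lie groups. The densities depend only on the polynomial congruences that these tuples satisfy modulo powers of $p_n$. Such congruences can be carried from one field to another, which gives the following statement.

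\begin{theorem}[Ultra product transfer]\label{transfer} Let $\bA$ and $\bA'$ be ultra products of $\Z_{p_n}$ and $\Z_{q_n}$, where $p_n,q_n\to\infty$. Assume that every polynomial in $\Z[t]$ with a root in $\bA$ has a root in $\bA'$. Then every measurable function $\bA^d\to[0,1]$ has the same density vector as some measurable function $(\bA')^d\to[0,1]$.
\end{theorem}

In the opposite direction we show that a dense set avoiding suitable configurations forces a two-step nilpotent structure to exist. This structure is first obtained by compactness, with no measurability. It is then shown to be measurable, and its frequencies are shown to solve the given equations.

\subsection{The compact case}

An {\bf affine configuration} is a two-dimensional configuration together with vectors $c_1,\dots,c_k\in\Z^2$. Its solutions in $B\subseteq[0,1]^2$ are the $x\in\R^l$ with $L_jx-c_j\in B$ for every $j$. We define $\ex(\cF,[0,1]^2)$ with Lebesgue measure. One-dimensional problems of this kind are classical; see for example \cite{MR}.

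\begin{theorem}[Uncomputability]\label{uncomp}
\begin{enumerate}
\item There is an absolute constant $\alpha>0$ such that, for every $0<\epsilon<\alpha$, no algorithm distinguishes the finite families $\cF$ of affine configurations with $\ex(\cF,[0,1]^2)\geq\alpha$ from those with $\ex(\cF,[0,1]^2)\leq\epsilon$.
\item If some algorithm computes $\ex(\cF,\T^2)$ to any requested precision for every finite family $\cF$ of configurations, then Hilbert's tenth problem over $\Q$ is decidable.
\end{enumerate}
\end{theorem}

Exact inequalities between densities are known to be undecidable for graphs \cite{HN} and for subsets of general abelian groups \cite{Li}. For dense graphs, however, extremal densities can be approximated by examining graphs of bounded size. Theorem \ref{uncomp} rules out approximation, so it is closer in kind to the results on sparse graph limits in \cite{BCLV}. Its proof is independent of those.

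\subsection{An example with a square root of $-1$}

Let $\rho$ be an integer with $\rho^2\equiv-1\pmod p$, and let $\{\cdot\}$ denote the fractional part. The number
$$\lambda(x)=\{x/p\}+\rho\{\rho x/p\}$$
is congruent to $(1+\rho^2)x/p$ modulo $1$, so it is an integer. Hence $\psi(x,y)=\lambda(x)y/p$ is a well defined map $\Z_p^2\to\T$. It is additive in $y$. In $x$ it is additive up to the carries $\kappa_1,\kappa_2\in\{0,1\}$ that occur when the fractional parts are added:
$$\psi(x,y)+\psi(x',y)-\psi(x+x',y)=\kappa_1\,y/p+\kappa_2\,\rho y/p .$$
This identity involves only the values of $\psi$ and of two characters at points related by linear equations.

Conversely, take frequencies $\beta_1,\beta_2\in\Z_p$ with carries $\kappa_1,\kappa_2$. Suppose that some $\lambda:\Z_p\to\Z_p$ satisfies
$$\lambda(x)+\lambda(x')-\lambda(x+x')=\kappa_1(x,x')\beta_1+\kappa_2(x,x')\beta_2 .$$
Put $x'=1$ and sum over $x$. The left side sums to $0$, and the $i$-th carry occurs $\beta_i$ times. We obtain $\beta_1^2+\beta_2^2=0$. In this way linear identities force a product of frequencies to vanish.

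The function $\psi$ is a two-dimensional relative of the periodic Heisenberg example in \cite{Sz}. Carry cocycles appear as solutions of multidimensional difference equations in Austin's work \cite{Au}, and the group $E_\xi$ of Section \ref{heis} is the Bohr lift used by Jamneshan and Tao \cite{JT}. The recent inverse theorems of Candela, Gonz\'alez-S\'anchez and Szegedy \cite{CGS1},\cite{CGS2} show that nilsequences suffice on all finite abelian groups. Our question is the complementary one: which of these structures does a given group carry?

\section{The theory of flat orbits and Heisenberg structures}

\subsection{Ultra product groups}

Fix a non-principal ultra filter on the natural numbers. The phrase ``almost all $n$'' refers to it, and so do limits of bounded sequences. Let $\bA$ be the ultra product of groups $A_n$, where either $A_n=\Z_{p_n}$ with $p_n\to\infty$, or $A_n=\T$ for every $n$.

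Ultra products of Borel sets are called {\bf internal}, and so are limits of Borel functions with values in a fixed compact metric space. The powers of $\bA$ carry the Loeb measure, for which Fubini's theorem holds. Every bounded measurable function agrees almost everywhere with an internal one, and every set of positive measure contains an internal set of positive measure. We also use countable saturation: countably many conditions on a sequence can be met simultaneously if every finite number of them can.

The group $\bA$ is divisible, so it has no proper subgroup of finite index. It follows that
\begin{equation}\label{gen}
\text{an internal set of positive measure generates }\bA .
\end{equation}

Let $F=(L_1,\dots,L_k)$ be a configuration with $k\geq 2$, let $p$ be large, and let $f_1,\dots,f_k$ be functions on $\Z_p^d$ bounded by $1$. The rank condition says that $L_i$ maps the kernel of $L_j$ onto $\Z_p^d$ whenever $i\neq j$. The usual Cauchy--Schwarz argument therefore gives
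\begin{equation}\label{gvn}
\Bigl|\mathbb E_x\prod_{j} f_j(L_jx)\Bigr|\leq\min_i\|f_i\|_{U_{k-1}},
\end{equation}
where $U_{k-1}$ is the Gowers norm on $\Z_p^d$.

The next lemma is a case of a theorem of Vena \cite{Ve}. We include a deduction from hypergraph removal.

\begin{lemma}\label{removal} If $p_n\to\infty$ and $B_n\subseteq\Z_{p_n}^d$ satisfy $t(F,1_{B_n})\to0$, then all solutions of $F$ can be destroyed by deleting $o(p_n^d)$ points of $B_n$.
\end{lemma}

\begin{proof} Let $V\leq(\Z_p^d)^k$ be the image of $x\mapsto(L_jx)_j$, and let $V_j=\{v\in V:v_j=0\}$. Choose $w_0\in V$ and $w_j\in V_j$ $(1\leq j\leq k)$ uniformly and independently, and put $v=w_0+\dots+w_k$. The event $E_j=\{v_j\in B_n\}$ does not depend on $w_j$, and $\bigcap E_j$ has probability $o(1)$.

The hypergraph removal lemma, in the form \cite{Tao} with arbitrary finite vertex classes, gives events $E_j'$ that do not depend on $w_j$, with $\bigcap E_j'=\emptyset$ and $\mathbb P(E_j\setminus E_j')=o(1)$. Delete $z$ if $\mathbb P(E_j\setminus E_j'\mid v_j=z)\geq1/k$ for some $j$. This deletes $o(p_n^d)$ points.

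Suppose that a solution $z\in V$ survives. The law of $(w_i)_{i\neq j}$ given $v=z$ is the same as its law given $v_j=z_j$. Hence, given $v=z$, each $E_j'$ fails with probability less than $1/k$. This contradicts $\bigcap E_j'=\emptyset$.
\end{proof}

\subsection{Flat orbits}

In this section and the next, $A_n=\Z_{p_n}$. A nilmanifold is a quotient $G/\Gamma$ of a connected, simply connected nilpotent Lie group by a lattice. We write $\mathfrak g$ for the Lie algebra. The facts about lattices used below can be found in \cite{CG}.

\begin{definition} A homomorphism $X:\Z^d\to\mathfrak g$ is {\bf flat} if its values commute and $\exp X(\Z^d)\subseteq\Gamma$. Then $x\mapsto\exp(X(x)/p)\Gamma$ is well defined on $\Z_p^d$. A {\bf flat orbit} is a map $y:\bA^d\to G/\Gamma$ that is the limit of such maps, with $G/\Gamma$ fixed and $X=X_n$, $p=p_n$.
\end{definition}

A finite tuple of flat orbits is a flat orbit in the product nilmanifold. Let $\mathcal N$ be the $\sigma$-algebra generated by all flat orbits.

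We use the inverse theorem of Green, Tao and Ziegler \cite{GTZ} in the following form. For given $s,d,\delta$ there are $c,C>0$ and finitely many filtered nilmanifolds such that every $f:\Z_p^d\to\mathbb C$ with $|f|\leq1$ and $\|f\|_{U_{s+1}}\geq\delta$ has correlation at least $c$ on $\{0,\dots,p-1\}^d$ with a function $\Phi(g(x)\Gamma)$. Here $G/\Gamma$ is on the list, $g$ is a polynomial sequence for the filtration, and $\Phi$ has Lipschitz norm at most $C$. The $d$-dimensional statement is in \cite{Sz}. It also follows from the case $d=1$ by a Freiman embedding of a box into an interval.

\begin{lemma}\label{inverse} If $f\in L^\infty(\bA^d)$ and $\mathbb E(f|\mathcal N)=0$, then all Gowers norms of $f$ vanish.
\end{lemma}

\begin{proof} We use the periodization idea of Manners \cite{Ma}. Suppose that some Gowers norm of $f$ is positive. By the inverse theorem and the Arzel\`a--Ascoli theorem, $f$ correlates with the limit of the functions
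\begin{equation}\label{cutoff}
\eta(x/p_n)\,\Phi(g_n(x)\Gamma),\qquad x\in\{0,\dots,p_n-1\}^d,
\end{equation}
where $G/\Gamma$ and $\Phi$ are fixed and $\eta$ is a continuous cutoff supported in $(0,1)^d$.

Let $\mathcal P$ be the group of polynomial maps $\R^d\to G$ for the filtration, and let $\mathcal P_\Gamma$ be the lattice of those mapping $\Z^d$ into $\Gamma$. Form the nilpotent Lie group $\widetilde G=\mathcal P\rtimes\R^d$, in which the element $\tau_v$ corresponding to $v\in\R^d$ acts by $\tau_v\gamma\tau_v^{-1}=\gamma(\cdot-v)$. It has the lattice $\widetilde\Gamma=\mathcal P_\Gamma\rtimes\Z^d$. The formula
$$\widetilde\Phi(\gamma\tau_v\widetilde\Gamma)=\sum_{w\in v+\Z^d}\eta(w)\,\Phi(\gamma(w)\Gamma)$$
defines a continuous function on $\widetilde G/\widetilde\Gamma$. If $\gamma_n(w)=g_n(p_nw)$, then (\ref{cutoff}) equals $\widetilde\Phi(\gamma_n\tau_{x/p_n}\widetilde\Gamma)$.

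Write $\gamma_n=c_n\zeta_n$ with $c_n$ bounded and $\zeta_n\in\widetilde\Gamma$. The homomorphism $X_n(x)=\log(\zeta_n\tau_x\zeta_n^{-1})$ is flat, and
$$\gamma_n\tau_{x/p_n}\widetilde\Gamma=c_n\exp(X_n(x)/p_n)\widetilde\Gamma .$$
Since $c_n$ has a limit, the limit of (\ref{cutoff}) is a continuous function of a flat orbit. This is a contradiction.
\end{proof}

\subsection{Changing the prime}

Let $\bA$ and $\bA'$ satisfy the assumption of Theorem \ref{transfer}. A rational number is $p$-integral if its denominator is prime to $p$.

\begin{lemma}\label{digits} Let $\theta_n\in\Q^N$ be $p_n$-integral for almost all $n$. There are $\theta_n'\in\Z^N$ such that, for every $R\in\Q[\Theta_1,\dots,\Theta_N,T,T^{-1}]$, the number $R(\theta_n,p_n)$ is $p_n$-integral for almost all $n$ if and only if $R(\theta_n',q_n)$ is $q_n$-integral for almost all $n$.
\end{lemma}

\begin{proof} We first check that a finite system of polynomial equations and inequations over $\Q$ with a solution in $\bA$ has one in $\bA'$. This argument goes back to Ax \cite{Ax}. Let $K$ be the algebraic closure of $\Q$ in the field generated by a solution. It is a number field, so by assumption it embeds in $\bA'$. The locus of the solution over $K$ is geometrically irreducible, and the inequations hold on a nonempty open part of it. By the Lang--Weil estimate \cite{LW}, this open part has a point in $\bA'$.

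By saturation it is enough to treat finitely many polynomials $R$. Write each as $T^{-m}R_0$ with a common $m\geq 1$ and $R_0\in\Q[\Theta,T]$. The first condition in the lemma says that $R_0(\theta,p)=0$ in the ultra product of the rings $\Z/p_n^m\Z$, where $\theta$ and $p$ are the classes of the given sequences.

This ultra product is a local $\Q$-algebra with residue field $\bA$. Its maximal ideal is generated by $p$, and $p^m=0\neq p^{m-1}$. By Cohen's structure theorem it is isomorphic to $\bA[T]/(T^m)$, with $p$ corresponding to $T$. The vanishing or non-vanishing of each $R_0(\theta,p)$ is thus implied by equations and inequations over $\Q$ that are satisfied by the coefficients of $\theta$. Solve these in $\bA'$. The same isomorphism for the primes $q_n$ gives $\theta_n'$.
\end{proof}

We need the following consequence of the quantitative equidistribution theorem of Green and Tao \cite[Theorem 8.6 and its erratum]{GT}. A horizontal character of $G/\Gamma$ is a continuous homomorphism $\eta:G\to\R$ with $\eta(\Gamma)\subseteq\Z$.

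\medskip
\noindent{\bf (E)} {\it Let $g_n:\Z^l\to G$ have $g_n(0)=1$, and let $\log g_n$ be polynomials of bounded degree. Assume that each orbit $g_n\Gamma$ is periodic in every variable. If the limit of the distributions of these orbits is not the Haar measure, then there is a nonzero horizontal character $\eta$ such that $\eta\circ g_n$ is integer valued for almost all $n$.}
\medskip

Indeed, apply their theorem to $g_n$ on $\{1,\dots,N\}^l$, using a rescaled lower central series as the filtration. It gives a character $\eta$ from a finite set, independent of $n$ and $N$, for which the nonconstant Taylor coefficients of $\eta\circ g_n$ are within $O(1/N)$ of integers. Now let $N\to\infty$ through multiples of the period.

\begin{lemma}\label{twin} For every flat orbit $y:\bA^d\to G/\Gamma$ there is an internal map $y':(\bA')^d\to G/\Gamma$ such that, for all integer $d\times l$ matrices $L_1,\dots,L_k$, the tuples $(y(L_jx))_j$ and $(y'(L_jx'))_j$ have the same distribution. Here $x\in\bA^l$ and $x'\in(\bA')^l$ are uniformly random.
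\end{lemma}

\begin{proof} Choose a basis of $\mathfrak g$ whose integer span $\Lambda$ satisfies $\exp\Lambda\subseteq\Gamma$, and in which $\log\Gamma$ has rational coordinates with bounded denominators. Let $\theta_n$ list the coordinates of $X_n(e_1),\dots,X_n(e_d)$. Lemma \ref{digits} gives $\theta_n'$, which we read as a homomorphism $X_n':\Z^d\to\Lambda$. Put
$$g_n(x)=\exp(X_n(x)/p_n),\qquad g_n'(x)=\exp(X_n'(x)/q_n).$$

Let $\Gamma[1/p]$ be the set of elements of $G$ whose $p^j$-th power lies in $\Gamma$ for some $j$. It is a subgroup, because $G$ is nilpotent. The maps $g_n$ and $g_n'$ take values in $\Gamma[1/p_n]$ and $\Gamma[1/q_n]$. For large $p$, an element of $\Gamma[1/p]$ lies in $\Gamma$ exactly when its logarithm is $p$-integral, because in that case a power of it with exponent prime to $p$ also lies in $\Gamma$.

Call two sequences of polynomial maps {\bf twins} if they arise from one polynomial in $x$ over $\Q[\Theta,T,T^{-1}]$ by the substitutions $(\theta_n,p_n)$ and $(\theta_n',q_n)$. For group valued maps we apply this definition to the logarithms. Products and inverses of twins are twins, by the Baker--Campbell--Hausdorff formula. A polynomial of degree less than $p$ has $p$-integral values on $\Z^l$ exactly when it has $p$-integral coefficients. So, by Lemma \ref{digits}, one twin has $p_n$-integral values for almost all $n$ if and only if the other has $q_n$-integral values for almost all $n$.

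Apply this to $g_n(x)^{-1}g_n(x+p_ne_i)$, which lies in $\Gamma$, and to its twin $g_n'(x)^{-1}g_n'(x+q_ne_i)$. It follows that $g_n'\Gamma$ is $q_n$-periodic for almost all $n$. Let $y'$ be the limit of these maps.

Now fix $L_1,\dots,L_k$. Start with $H=G^k$ and the twins $h_n=(g_n\circ L_j)_j$ and $h_n'=(g_n'\circ L_j)_j$. We keep the following properties while decreasing $\dim H$:
\begin{itemize}
\item $H$ is a connected rational subgroup of $G^k$;
\item $h_n$ and $h_n'$ are twins, equal to $1$ at $0$, with values in $H\cap\Gamma[1/p_n]^k$ and $H\cap\Gamma[1/q_n]^k$ respectively;
\item the orbits $h_n\Gamma^k$ and $h_n'\Gamma^k$ are unchanged.
\end{itemize}
If both orbits equidistribute in $H/(H\cap\Gamma^k)$, we are done. Otherwise, say the first does not; the other case is symmetric. By (E), some nonzero horizontal character $\eta$ of $H$ makes $\eta\circ h_n$ integer valued.

Every horizontal character takes values in $\Z[1/p_n]$ on $h_n$. We may therefore divide $\eta$ by an integer and assume that $\eta(\gamma)=1$ for some $\gamma\in H\cap\Gamma^k$. The twin $\eta\circ h_n'$ has $q_n$-integral values in $\Z[1/q_n]$, so it is integer valued too. Replace $H$, $h_n$, $h_n'$ by
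$$\ker\eta,\qquad h_n\gamma^{-\eta\circ h_n},\qquad h_n'\gamma^{-\eta\circ h_n'} .$$
The three properties persist and the dimension drops, so the process ends.
\end{proof}

\noindent{\it Proof of Theorem \ref{transfer}.} By (\ref{gvn}) and Lemma \ref{inverse}, the functions $f$ and $\mathbb E(f|\mathcal N)$ have the same density vector. The latter is an $L^1$ limit of functions $\Phi\circ y$, where $y$ is a flat orbit and $\Phi$ is continuous with values in $[0,1]$. Each $t(F,\cdot)$ is continuous in $L^1$ on such functions. By Lemma \ref{twin}, $\Phi\circ y'$ has the same density vector as $\Phi\circ y$. Finally, the set of density vectors on $(\bA')^d$ is closed, by saturation. \qed

\subsection{Heisenberg structures}\label{heis}

From now on we regard $\Z_p$ as the subgroup of order $p$ in $\T$. For $A=\Z_p$ or $\T$, the characters of $A$ are the maps $x\mapsto\beta x$, where $\beta$ lies in the ring $\hat A=\Z/p\Z$ or $\Z$. We write $|\cdot|$ for the maximum norm on $\R^r$ and for the corresponding distance from $0$ on a torus.

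Fix a bilinear map $Q:\Z^r\times\Z^r\to\Z^m$ and put
$$\varrho=\frac1{1000r},\qquad\alpha=\varrho^{r+m}.$$

\begin{definition} A {\bf $Q$-structure} on an abelian group $A$ is a pair $(\xi,\psi)$ of the following kind. The map $\xi:A\to\T^r$ is a homomorphism. It defines the group
$$E_\xi=\{(x,u)\in A\times\R^r:u\bmod\Z^r=\xi(x)\},$$
whose elements $(x,u)$ are called lifts of $x$. The map $\psi:E_\xi\times A\to\T^m$ is additive in each variable and satisfies
$$\psi((0,u),y)=Q(u,\xi(y))\qquad(u\in\Z^r,\ y\in A).$$
Let $a\in[0,1]^r$ with $a_1=1/2$, and let $b\in\T^m$. The {\bf cell} with centre $(a,b)$ and radius $R$ is the set of $(x,y)\in A^2$ for which $x$ has a lift $(x,u)$ with
$$|u-a|\leq R,\qquad|\psi((x,u),y)-b|\leq R .$$
\end{definition}

No measurability is required in this definition. Structures and cells pull back along homomorphisms. We use only the radii $\varrho$ and $2\varrho$, for which the lift in the definition is unique.

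\begin{lemma}\label{construct} Let $A=\T$, or $A=\Z_p$ with $p$ large. If $\beta\in\hat A^r$ satisfies $Q(\beta,\beta)=0$ and $\beta_1\neq0$, then $A$ has a $Q$-structure with $\xi(x)=\beta x$ and with a Borel cell of radius $\varrho$ and measure at least $\alpha$.
\end{lemma}

\begin{proof} Represent $\beta$ by an integer vector and $x$ by a real number. A lift of $x$ has $u=\beta x+v$ with $v\in\Z^r$. The vector $Q(u,\beta)=xQ(\beta,\beta)+Q(v,\beta)$ is therefore integral, and $\psi((x,u),y)=Q(u,\beta)y$ defines a $Q$-structure.

The set of $x$ with $|\beta_1x-1/2|\leq\varrho$ has measure at least $\varrho$. For such $x$ and any $y$, a uniformly random choice of $a_2,\dots,a_r$ and $b$ puts $(x,y)$ in the cell with probability $(2\varrho)^{r-1+m}$. So some centre works.
\end{proof}

\begin{lemma}\label{recur} There is $J=J(r,m)\geq2$ such that, in any $Q$-structure, if $z+h,z+2h,\dots,z+Jh$ lie in a cell of radius $\varrho$, then $z$ lies in the concentric cell of radius $2\varrho$.
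\end{lemma}

\begin{proof} By Weyl's theorem and compactness there is $J_1$ such that, for all $c,c'\in\T^m$, some $1\leq j\leq J_1$ satisfies $|jc+j^2c'|\leq\varrho$. By the pigeonhole principle there is $J_2$ such that, for every $h$, some multiple $ih=(s,t)$ with $1\leq i\leq J_2$ satisfies $|\xi(s)|\leq\varrho/J_1$. Take $J=2J_1J_2$.

Write $z=(x,y)$. Let $w$ be the lift of $s$ whose real part has norm at most $\varrho/J_1$. Since $z+ih$ lies in the cell, $x$ has a lift $\tilde x$ within $2\varrho$ of $a$. For $1\leq j\leq J_1$, the lift of $x+js$ within $\varrho$ of $a$ must then be $\tilde x+jw$. Hence
$$\psi(\tilde x,y)+j\bigl(\psi(\tilde x,t)+\psi(w,y)\bigr)+j^2\psi(w,t)$$
is within $\varrho$ of $b$ for all these $j$. A suitable $j$ gives $|\psi(\tilde x,y)-b|\leq2\varrho$.
\end{proof}

\subsection{Automatic measurability}

Let $\hat\bA$ be the ultra product of the rings $\hat A_n$. Each $\beta\in\hat\bA$ defines an {\bf internal character} $x\mapsto\beta x=\lim\beta_nx_n\in\T$. If $\beta\neq0$, then $\beta x$ is uniformly distributed on $\T$. In particular the character determines $\beta$.

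\begin{lemma}\label{stein} If a homomorphism $\chi:\bA\to\T$ stays within $1/100$ of a constant on an internal set $D$ of positive measure, then $\chi$ is an internal character.
\end{lemma}

\begin{proof} By Bogolyubov's lemma, applied in each $A_n$, the set $2D-2D$ contains $\{x:|\gamma x|<1/10\}$ for some finite tuple $\gamma\in\hat\bA^k$. On this set $|\chi|\leq1/25$. Considering $x,2x,\dots,Nx$, we see that $|\gamma x|<1/(10N)$ implies $|\chi(x)|\leq1/(25N)$. Thus $\chi$ factors through a continuous character of the closure of $\gamma\bA$ in $\T^k$. So it is an integer combination of the $\gamma_i$.
\end{proof}

\begin{lemma}\label{rigid} Suppose that a cell of radius $2\varrho$ in a $Q$-structure on $\bA$ contains an internal set $B$ of positive measure. Then $\xi(x)=\beta x$ for some $\beta\in\hat\bA^r$ with $\beta_1\neq0$ and $Q(\beta,\beta)=0$.
\end{lemma}

\begin{proof} By Fubini's theorem there is an internal set $D_1$ of positive measure such that the section of $B$ over each $x\in D_1$ has positive measure. Let $D_2$ be such a set for the second coordinate. On $D_1$ the map $\xi$ is within $2\varrho$ of $a$. Lemma \ref{stein} gives $\xi(x)=\beta x$, and $a_1=1/2$ gives $\beta_1\neq0$.

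Define the standard lift and the carries by
$$\tilde x=\bigl(x,\lim\{\beta_nx_n\}\bigr),\qquad\kappa_n(x,x')=\{\beta_nx\}+\{\beta_nx'\}-\{\beta_n(x+x')\}\in\{0,1\}^r .$$
With $\kappa=\lim\kappa_n$ we have $\tilde x+\widetilde{x'}=\widetilde{x+x'}+(0,\kappa(x,x'))$.

\medskip
\noindent{Claim I.} {\it There is a homomorphism $\lambda:E_\xi\to\hat\bA^m$ with $\psi(w,y)=\lambda(w)y$. It satisfies $\lambda(0,u)=Q(u,\beta)$.}
\medskip

The elements $w$ for which the components of $\psi(w,\cdot)$ are internal characters form a subgroup. It contains $\{0\}\times\Z^r$, by the definition of a $Q$-structure. By Lemma \ref{stein} it contains a lift of each point of $D_1$. By (\ref{gen}) it is all of $E_\xi$.

\medskip
\noindent{Claim II.} {\it For every $y\in\bA$ the function $x\mapsto\psi(\tilde x,y)$ is internal.}
\medskip

The elements $y$ with this property form a subgroup, so by (\ref{gen}) we may assume $y\in D_2$. Choose a real $m\times r$ matrix $M$ with entries in $[-1/2,1/2]$ such that $Mu\equiv\psi((0,u),y)$ for $u\in\Z^r$. Then $\psi((x,u),y)-Mu$ depends only on $x$ and is a homomorphism $\bA\to\T^m$. On the section of $B$ over $y$ it is within $3r\varrho<1/100$ of $b-Ma$. Lemma \ref{stein} shows that it is internal, and the claim follows.

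\medskip
\noindent{Claim III.} {\it There are Borel maps $\lambda_n:A_n\to\hat A_n^m$ such that, for every $x\in\bA$, the sequence $\lambda_n(x_n)$ represents $\lambda(\tilde x)$.}
\medskip

By a random choice, finitely many translates $B-(s_i,t_i)$ have a union $S$ of measure greater than $0.99$. For $(x,y)\in S$ take the first $i$ with $(x+s_i,y+t_i)\in B$. The lift of $x+s_i$ close to $a$ is $\tilde x+w$, where $w$ is one of finitely many lifts of $s_i$ and depends internally on $x$. By additivity, $\psi(\tilde x,y)=\lambda(\tilde x)y$ is within $2\varrho$ of
$$\theta(x,y)=b-\psi(\tilde x,t_i)-\psi(w,y+t_i).$$
By Claims I and II, $\theta$ is an internal function on $S$.

Let $D$ be the ultra product of the sets of $x_n$ over which the section of $S_n$ has measure at least $0.9$. The measure of $D$ is at least $0.9$. On $A_n$, for large $n$, at most one $\ell\in\hat A_n^m$ can satisfy
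$$|\ell y-\theta_n(x_n,y)|\leq3\varrho$$
for a set of $y$ of measure at least $0.9$. Indeed, the difference of two such elements would be at most $6\varrho$ on a set of measure at least $0.8$. Taking this $\ell$ when it exists, and $0$ otherwise, gives Borel maps that represent $\lambda(\tilde x)$ for all $x\in D$.

An arbitrary $x$ can be written as $x'+x''$ with $x',x''\in D$, for a set of $x'$ of positive measure. Every such representation gives
$$\lambda(\tilde x)=\lambda(\widetilde{x'})+\lambda(\widetilde{x''})-Q(\kappa(x',x''),\beta).$$
On $A_n$, let $\lambda_n(x_n)$ be the first value, in a fixed enumeration of $\hat A_n^m$, that the corresponding right side takes on a set of such $x'$ of positive measure. This proves the claim.

\medskip

Since $\lambda$ is a homomorphism, Claim III shows that for almost all $n$ and all $x,x'\in A_n$,
\begin{equation}\label{cocycle}
\lambda_n(x)+\lambda_n(x')-\lambda_n(x+x')=Q(\kappa_n(x,x'),\beta_n).
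\end{equation}
If $A_n=\Z_p$, put $x'=1/p$ and sum over $x$. The left side sums to $0$ in $\hat A_n^m$. The carries sum to $p\{\beta_n/p\}\equiv\beta_n\pmod p$. Hence $Q(\beta_n,\beta_n)=0$.

If $A_n=\T$, then (\ref{cocycle}) says that $\lambda_n(x)-Q(\{\beta_nx\},\beta_n)$ is a Borel homomorphism $\T\to\R^m$. It is therefore zero. Thus $xQ(\beta_n,\beta_n)$ is integral for every real $x$, and again $Q(\beta_n,\beta_n)=0$.
\end{proof}

\subsection{Forbidden configurations}

Let $\cF_Q$ be the family of all two-dimensional configurations that have no solution in any cell of radius $\varrho$, in any $Q$-structure on any abelian group.

We also need an affine version. An {\bf anchor} for a $Q$-structure on $A$ is a homomorphism $\nu:A\to\R$ with $\nu\bmod\Z=\xi_1$. We apply it to points of $A^2$ coordinatewise. Let $\cF_Q'$ be the family of affine configurations $(L_j,c_j)_j$ for which there is no anchored $Q$-structure with a cell $C$ of radius $\varrho$ and an element $x\in A^l$ such that
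$$L_jx\in C\quad\text{and}\quad\nu(L_jx)\in c_j+[0,1]^2\quad\text{for all }j .$$

Membership in these families is decidable, uniformly in $Q$. To see this, pull the structure back to $\Z^l$, so that $x$ becomes the standard basis $e_1,\dots,e_l$. A $Q$-structure on $\Z^l$ is given freely by lifts $(e_i,u_i)$ with $u_i\in[0,1]^r$ and by the values $\psi((e_i,u_i),e_j)$. The integer vectors needed to move lifts close to $a$ lie in a computable finite range. For each choice of them, what remains is a system of rational linear inequalities in real and integer unknowns.

\begin{lemma}\label{compact} Let $W$ be a torsion-free abelian group. Let $B\subseteq W^2$ be a set in which the two coordinates of each point are linearly independent over $\Z$. If $B$ contains no solution of any member of $\cF_Q$, then $B$ lies in a cell of radius $2\varrho$ of some $Q$-structure on $W$.
\end{lemma}

\begin{proof} Let $V\leq W$ be finitely generated and let $B_0=\{z_1,\dots,z_k\}\subseteq B\cap V^2$. If $x=(x_1,\dots,x_l)$ is a basis of $V$, then $z_j=L_jx$ for integer matrices $L_j$ of rank $2$. Introduce new two-dimensional variables $h_1,\dots,h_k$ and consider the forms
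\begin{equation}\label{blowup}
L_jx+ih_j\qquad(1\leq j\leq k,\ 1\leq i\leq J).
\end{equation}
Any two of these have joint rank $4$, so they form a configuration. It has a solution in $B$, with all $h_j=0$. It is therefore not in $\cF_Q$, and so it has a solution in a cell of radius $\varrho$ over some group $A$.

The values of the variables $x$ in this solution define a homomorphism $V\to A$. Pull the structure back along it. By Lemma \ref{recur} we obtain a $Q$-structure on $V$ with a cell of radius $2\varrho$ containing $B_0$.

Index these structures by the directed set of pairs $\iota=(V,B_0)$, and take limits along an ultra filter containing all the tails. Put $\xi=\lim\xi_\iota$. For $(x,u)\in E_\xi$, let $u_\iota$ be the lift of $\xi_\iota(x)$ nearest to $u$, and put
$$\psi((x,u),y)=\lim\psi_\iota((x,u_\iota),y).$$
Any given additive relation between lifts holds for the corresponding $u_\iota$ for almost all $\iota$. So $(\xi,\psi)$ is a $Q$-structure on $W$. The centres converge, and the conditions defining a cell are closed. Hence the limiting cell contains $B$.
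\end{proof}

We now attach a bilinear map $Q$ to a polynomial, by the usual Veronese reduction to quadrics. Write $P=\sum_\mu c_\mu\mu$, where $\mu$ runs over the monomials in $t_1,\dots,t_s$ of degree at most $D$, with $D\geq1$. Index the coordinates of $\Z^r$ by these monomials, with the monomial $1$ first. Let the components of $Q(u,v)$ be
\begin{equation}\label{veronese}
u_1v_{\mu t_i}-u_\mu v_{t_i}\quad(\deg\mu<D,\ 1\leq i\leq s)\qquad\text{and}\qquad u_1\sum_\mu c_\mu v_\mu .
\end{equation}
Over a field, the solutions of $Q(\beta,\beta)=0$ with $\beta_1\neq0$ are exactly the nonzero multiples of the vectors $(\mu(t))_\mu$ with $P(t)=0$. Over $\Z$, the solutions with $\beta_1=1$ correspond to the integer zeros of $P$. The numbers $r$ and $m$, and therefore $\alpha$, depend only on $s$ and $D$.

\subsection{Extremal densities and limit spaces for $\Z_p^d$}

\noindent{\it Proof of Theorem \ref{univ}.} Take $Q$ from (\ref{veronese}) and list $\cF_Q$ as $F_1,F_2,\dots$. If $p$ is large and $P$ has a zero modulo $p$, then the cell given by Lemma \ref{construct} has density at least $\alpha$ and avoids all of $\cF_Q$.

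It remains to find $n$ such that $\{F_1,\dots,F_n\}$ satisfies the second statement for all $p\geq n$. Suppose that there is none. Then there are primes $p_n\geq n$ modulo which $P$ has no zero, and sets $B_n\subseteq\Z_{p_n}^2$ of density greater than $\epsilon$ avoiding $F_1,\dots,F_n$. Their ultra product avoids all of $\cF_Q$.

The points of $\bA^2$ with linearly dependent coordinates form a null set. Pass to an internal subset $B$ of positive measure that contains none of them. The group $\bA$ is torsion-free, so Lemma \ref{compact} puts $B$ in a cell of radius $2\varrho$. Lemma \ref{rigid} now gives a zero of $P$ modulo $p_n$ for almost all $n$. This is a contradiction. \qed

\bigskip

\noindent{\it Proof of Theorems \ref{frob} and \ref{spaces}.} Say that a sequence of primes $p_n\to\infty$ {\bf approaches} $\sigma\in\mathfrak G$ if suitable conjugates of $\Frob_{p_n}$ converge to $\sigma$. By Chebotarev's theorem every $\sigma$ is approached by some sequence. For such a sequence, a nonzero polynomial has a root modulo $p_n$ for all large $n$ if it has a root fixed by $\sigma$. Otherwise it has no root modulo $p_n$ for any large $n$.

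The limit of the sets $\cL_d(p_n)$ along the ultra filter is the set of density vectors on $\bA^d$. By Theorem \ref{transfer}, this set is the same for all sequences approaching $\sigma$. Call it $\cL_d(\sigma)$. The same applies to every subsequence, so $\cL_d(p_n)\to\cL_d(\sigma)$ in the ordinary sense. If $\tau$ lies in the closed subgroup generated by $\sigma$, then $\tau$ fixes everything that $\sigma$ fixes. In that case Theorem \ref{transfer} gives $\cL_d(\sigma)\subseteq\cL_d(\tau)$.

The mean of a function is one of the coordinates of its density vector. Let $\phi_\cF(\sigma)$ be the largest mean among the vectors in $\cL_d(\sigma)$ whose $F$-coordinate vanishes for every $F\in\cF$. Let $p_n$ approach $\sigma$. Taking limits of extremal sets gives
$$\limsup\ex(\cF,\Z_{p_n}^d)\leq\phi_\cF(\sigma).$$
Conversely, choose functions $f_n$ whose density vectors converge to a maximizing vector. For fixed $\delta>0$, the sets $\{f_n\geq\delta\}$ have density at least $\phi_\cF(\sigma)-\delta-o(1)$. Their $F$-densities tend to $0$ for each $F\in\cF$. By Lemma \ref{removal} it follows that $\ex(\cF,\Z_{p_n}^d)\to\phi_\cF(\sigma)$.

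Both $\cL_d(\sigma)$ and $\phi_\cF(\sigma)$ are thus limits along every sequence approaching $\sigma$. They are therefore class functions, and a diagonal choice of primes shows that they are continuous. The group $\mathfrak G$ is compact and metrizable, so every sequence of primes tending to infinity has a subsequence along which $\Frob_p$ converges. This gives the two asymptotic statements. The inequality $\phi_\cF(\sigma^j)\geq\phi_\cF(\sigma)$ follows from the inclusion of limit spaces.

Finally let $d\geq2$ and $\cL_d(\sigma)\subseteq\cL_d(\tau)$. Then $\phi_\cF(\sigma)\leq\phi_\cF(\tau)$ for every $\cF$. Theorem \ref{univ} holds in dimension $d$ as well. To see this, append $d-2$ new variables to each form, using different variables for different forms. A set avoids the new family exactly when its projection to the plane avoids the old one, so the extremal density is unchanged.

It follows that every polynomial with a root fixed by $\sigma$ has a root fixed by $\tau$. Hence every number field fixed by $\sigma$ is fixed by a conjugate of $\tau$. By compactness of $\mathfrak G$, one conjugate of $\tau$ fixes the whole fixed field of $\sigma$. By Galois theory this conjugate lies in the closed subgroup generated by $\sigma$. \qed

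\subsection{The torus and the square}

\begin{lemma}\label{cont} Let $Q$ be attached to $P$ by (\ref{veronese}). List $\cF_Q$ as $F_1,F_2,\dots$ and $\cF_Q'$ as $F_1',F_2',\dots$.
\begin{enumerate}
\item If $P$ has a rational zero, then $\ex(\cF_Q,\T^2)\geq\alpha$. Otherwise $\ex(\{F_1,\dots,F_n\},\T^2)\to0$.
\item If $P$ has an integer zero, then $\ex(\cF_Q',[0,1]^2)\geq\alpha$. Otherwise $\ex(\{F_1',\dots,F_n'\},[0,1]^2)\to0$.
\end{enumerate}
\end{lemma}

\begin{proof} The lower bounds come from Lemma \ref{construct}. In the first case we clear denominators to get $\beta\in\Z^r$. In the second case $\beta_1=1$, so the identity map is an anchor for the pullback of the structure to $\R$. The part of the pulled back cell that lies in $[0,1]^2$ therefore avoids $\cF_Q'$.

For the other direction, suppose that there are Borel sets $B_n$ of measure greater than a fixed $\epsilon>0$ that avoid the first $n$ members of the list. Let $W$ be the group of bounded real sequences, identified when they agree for almost all $n$. It is torsion-free, and $\bA=W/\Z$ is the ultra power of $\T$. Let $B\subseteq\bA^2$ be the ultra product of the images of the $B_n$. Pass to an internal subset of positive measure in which every point has linearly independent coordinates. Let $\widetilde B\subseteq W^2$ be its preimage. By (\ref{gen}), the first coordinates of the points of $\widetilde B$ generate $W$, and so do the second coordinates.

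In the first case Lemma \ref{compact} puts $\widetilde B$ in a cell of radius $2\varrho$ of a $Q$-structure on $W$.

In the second case we repeat the proof of that lemma with constant terms. For each $z_j\in B_0$ choose $c_j\in\Z^2$ such that $z_j-c_j$ lies in the ultra product of the $B_n$. Subtract $c_j$ from the corresponding forms in (\ref{blowup}). The resulting affine configuration is not in $\cF_Q'$, so the structure obtained on $V$ comes with an anchor $\nu_\iota$. The forms with $i=1,2$ show that $\nu_\iota(z_j)\in c_j+[-1,2]^2$. Hence $|\nu_\iota(z)-\lim z|\leq2$ on $B_0$, where $\lim z\in\R^2$ is the limit of the bounded sequence $z$. The anchors therefore have a finite limit on a generating set of $W$. We obtain a cell of radius $2\varrho$ containing $\widetilde B$, together with an anchor $\nu$ such that $\nu-\lim$ is bounded on $\widetilde B$.

In both cases the structure descends to $\bA$. The set $\widetilde B$ is invariant under $\Z^2$, so all multiples of $\xi(1)$ are within $4\varrho$ of $0$. Thus $\xi(1)=0$, and $e=(1,0)$ belongs to $E_\xi$. Let $(x,y)\in\widetilde B$ and let $w$ be the lift of $x$ close to $a$. For all $j\in\Z$, both $\psi(w+je,y)$ and $\psi(w,y+j)$ are within $2\varrho$ of $b$. Hence $\psi(e,y)=\psi(w,1)=0$. Such elements $y$ generate $W$. Such elements $w$, together with $\{0\}\times\Z^r$, generate $E_\xi$, and $\psi((0,u),1)=Q(u,\xi(1))=0$. So $\psi(e,\cdot)$ and $\psi(\cdot,1)$ vanish, which gives the descent.

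Lemma \ref{rigid} now gives $\xi(x)=\beta x$, where $\beta_n\in\Z^r$ has nonzero first coordinate and $Q(\beta_n,\beta_n)=0$ for almost all $n$. So $P$ has a rational zero, which proves the first statement.

In the second case $\nu-\lim$ is bounded on $\Z$, so it vanishes there and defines a homomorphism $\bA\to\R$. This homomorphism is bounded on an internal set $D$ of positive measure. Finitely many translates of $D-D$ cover $\bA$, so it is bounded on $\bA$ and hence zero. Therefore $\beta_1=1$, and $P$ has an integer zero.
\end{proof}

\noindent{\it Proof of Theorem \ref{uncomp}.} By the Davis--Putnam--Robinson--Matiyasevich theorem \cite{Mat}, there is a polynomial $P(c,t_1,\dots,t_s)$ such that the set of natural numbers $c$ for which $P(c,\cdot)$ has an integer zero is not recursive. The constant $\alpha$ attached to $P(c,\cdot)$ can be taken independent of $c$.

Suppose that an algorithm as in the first statement exists. Given $c$, list $\cF_Q'$ effectively and run the algorithm in parallel on all its finite initial segments. At the same time search for an integer zero. By Lemma \ref{cont}, the algorithm reports a small value on some initial segment exactly when there is no zero. One of the two searches therefore ends, and this decides the set. This is a contradiction.

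For the second statement let $P$ be arbitrary. Search in parallel for a rational zero of $P$ and for an $n$ with $\ex(\{F_1,\dots,F_n\},\T^2)<\alpha$. By Lemma \ref{cont}, exactly one of these searches succeeds. \qed

\end{document}
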